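\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Conjugate varieties with different\\ stable homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the stable homotopy type of a smooth projective variety over a
number field can depend on the complex embedding of the field, even when the
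variety is simply connected. Every automorphism of $\C$ whose cyclotomic
character is not $\pm1$ changes the stable homotopy type of some variety. The
remaining automorphisms preserve the stable homotopy type of $V\vee V$ for
every smooth projective $V$, and that of $V$ itself if Hodge classes are
absolute.
\end{abstract}

A complex variety $V$ and its conjugate $\sigma V$ by a field automorphism
$\sigma$ of $\C$ have the same profinite homotopy type \cite{am}, but Serre
\cite{se64} found that their fundamental groups can differ. Abelson \cite{ab}
then gave examples with the same finite fundamental group and different
homotopy types. Conjugate varieties have since been distinguished by their
real cohomology algebras (Charles \cite{ch} and, in the simply connected case,
Schreieder \cite{sc}) and by their integral cohomology rings (Shen and Zhang
\cite{sz}, for character varieties). The invariants used in these papers are
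all lost on suspension, whereas the cohomology groups and the mod $p$ Steenrod
operations, which survive suspension, are unchanged by conjugation. This leaves
the question of whether $V$ and $\sigma V$ are always \emph{stably} equivalent,
that is, whether they become homotopy equivalent after enough suspensions.
Equivalently, does the Betti realization of the motivic suspension spectrum of
a variety over a number field depend on the complex embedding? We know of no
earlier answer.

We prove that it does. Let $\chi\colon\Aut(\C)\to\Zh^{\times}$ be the
cyclotomic character, and write $rV$ for the wedge of $r$ copies of $V$.

\medskip\noindent\textbf{Theorem.} {\itshape Let $\sigma\in\Aut(\C)$ and
$r\geq1$.
\begin{enumerate}
\item[(a)] If $\chi(\sigma)^{r}\neq\pm1$, there is a smooth projective variety
$V$, defined over a cyclotomic field, such that $rV$ and $r(\sigma V)$ are not
stably equivalent.
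\item[(b)] If $\chi(\sigma)^{2}\neq1$, there is a simply connected smooth
projective variety $W$, defined over a number field, such that $W$ and
$\sigma W$ are not stably equivalent.
\item[(c)] If $\chi(\sigma)^{r}=\pm1$ and $r$ is even, then $rV$ and
$r(\sigma V)$ are stably equivalent for every smooth projective $V$. If Hodge
classes are absolute, this is also true for odd $r$.
\end{enumerate}}

The question is answered by (a) with $r=1$, or by (b). Only the last sentence
of (c) is conditional. The fact that the stable type is governed by $\chi$
contrasts with the behaviour of the fundamental group, through which the whole
Galois group of $\Q$ acts faithfully \cite{bcg}.

The first section reduces the comparison of $V$ with $\sigma V$ to a question
about determinants, and proves (c). In the second section we use the Segal
conjecture to produce varieties on which every profinite stable self-map acts
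by congruent scalars in degrees $2$ and $4$. Conjugation acts in these degrees
by $\chi$ and $\chi^{2}$, and this gives (a); a blow-up then gives (b).
\medskip

Unless we say otherwise, varieties are connected, smooth and projective over
$\C$. We use the same symbol for a variety, for its space of complex points
(with a base point), and for the suspension spectrum of that space. The group
of stable maps from $X$ to $Y$ is $\{X,Y\}$, and $\simeq$ means stable
equivalence. A map is $n$-connected if it is bijective on $\pi_{i}$ for $i<n$
and surjective on $\pi_{n}$. The circle group is $T$, and $\mu_{k}$ is its
subgroup of order $k$. The symbol $\pm$ always stands for one of the two
integers $1,-1$, and never for a sign varying with the prime.

\section{Conjugation of stable homotopy types}

\begin{para}\label{p1}
For finite spectra $X$ and $Y$, the group $\{X,Y\}$ is finitely generated. We
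call the elements of $\{X,Y\}\otimes\Zh$ \emph{profinite maps}. They can be
composed, and the invertible ones are the \emph{profinite equivalences}. Let
$L^{k}(X)=H^{k}(X,\Z)/\text{torsion}$. A profinite equivalence
$f\colon X\to Y$ induces isomorphisms
$L^{k}(Y)\otimes\Zh\to L^{k}(X)\otimes\Zh$. We let
\[
d_{k}(f)\in\Zh^{\times}
\]
be the determinant with respect to bases of the two lattices. It is well
defined up to sign, and it equals $\pm1$ when $f$ is an actual stable
equivalence.
\end{para}

\begin{para}\label{p2}
Let $\pi_{i}^{s}$ be the $i$th stable homotopy group of spheres, and put
$e_{n}=\prod_{i=1}^{2n}|\pi_{i}^{s}|^{2}$. For a variety $V$ with Betti numbers
$b_{k}$, the integer $kb_{k}$ is even, and a generator of
$\bigwedge^{b_{k}}H^{k}(V,\Q)\subset H^{kb_{k}}(V^{b_{k}},\Q)$ is a Hodge
class. We call it a \emph{determinant class} of degree $k$.
\end{para}

\begin{theorem}\label{t1}
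Let $V$ be a variety of dimension $n$, and let $\sigma\in\Aut(\C)$.
\begin{enumerate}
\item[(a)] We have
$V\vee S^{1}\vee\dots\vee S^{2n}\simeq\sigma V\vee S^{1}\vee\dots\vee S^{2n}$.
The conjugates of $V$ have at most $e_{n}^{2n}$ stable homotopy types.
\item[(b)] Suppose that $\chi(\sigma)^{r}\equiv\pm1 \pmod{e_{n}}$. If $r$ is
even, or if the determinant classes of $V$ of even degree are absolute Hodge
classes in the sense of \cite{de}, then $rV\simeq r(\sigma V)$.
\end{enumerate}
\end{theorem}

Part (b) contains statement (c) of the introduction. The proof needs a
profinite equivalence $V\to\sigma V$, its determinants, and a criterion for
replacing it with an actual equivalence.

\subsection{The profinite equivalence}

The following is the stable form of the Galois symmetry of Artin and Mazur
\cite{am} and Sullivan \cite{su}.

\begin{proposition}\label{fsigma}
There is a profinite equivalence $f_{\sigma}\colon V\to\sigma V$ which induces
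a ring isomorphism on cohomology with coefficients in $\Zh$, and which
satisfies
\begin{equation}\label{c1}
f_{\sigma}^{*}\,c_{1}(\sigma\mathcal{L})=\chi(\sigma)\,c_{1}(\mathcal{L})
\end{equation}
for every algebraic line bundle $\mathcal{L}$ on $V$.
\end{proposition}

\begin{proof}
The projection $\sigma V\to V$ is an isomorphism of schemes. By the comparison
theorem \cite[12.9]{am}, it gives a natural bijection $[\sigma V,K]\to[V,K]$
for connected pointed spaces $K$ with finite homotopy groups, almost all zero.
On applying this to truncations of infinite loop spaces, we get a natural
isomorphism $\{\sigma V,Y\}\to\{V,Y\}$ for all spectra $Y$ with finite homotopy
groups. For Eilenberg--MacLane spectra it is the isomorphism on \'etale
cohomology with coefficients in $\Z/m$.

Now let $Y$ be finite. Smash it with the Moore spectra $S/m$ and pass to the
limit over $m$. The result is an isomorphism
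$\{\sigma V,Y\}\otimes\Zh\to\{V,Y\}\otimes\Zh$, natural in $Y$. By the Yoneda
lemma it is composition with a profinite equivalence $f_{\sigma}$, and by
naturality $f_{\sigma}$ induces the \'etale isomorphism on cohomology. This
isomorphism is multiplicative, and with coefficients in $\mu_{m}$ it preserves
first Chern classes. Since $\sigma$ raises the generator $e^{2\pi i/m}$ of
$\mu_{m}$ to the power $\chi(\sigma)$, we obtain (\ref{c1}).
\end{proof}

\begin{lemma}\label{det}
Write $\chi=\chi(\sigma)$ and $d_{k}=d_{k}(f_{\sigma})$. Then
$d_{k}^{2}=\pm\chi^{kb_{k}}$. If $k$ is odd, or if the determinant class of
degree $k$ is absolute, then $d_{k}=\pm\chi^{kb_{k}/2}$.
\end{lemma}

\begin{proof}
Let $h$ and $h'$ be the classes of an ample line bundle on $V$ and of its
conjugate. They have the same degree, and so (\ref{c1}) shows that
$\int_{V}f_{\sigma}^{*}x=\chi^{n}\int_{\sigma V}x$. For $k\leq n$, the integral
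form $Q(x,y)=\int xyh^{n-k}$ on $L^{k}(V)$ is nondegenerate over $\Q$ by the
hard Lefschetz theorem. With $Q'$ the corresponding form for $\sigma V$, we
have
\[
Q(f_{\sigma}^{*}x,f_{\sigma}^{*}y)=\chi^{k}Q'(x,y).
\]
Hence $d_{k}^{2}\chi^{-kb_{k}}=\det Q'/\det Q$ lies in
$\Zh^{\times}\cap\Q^{\times}=\{\pm1\}$. For odd $k$ the forms are alternating,
and we can use Pfaffians in place of determinants. The case $k>n$ follows
because Poincar\'e duality gives $d_{k}d_{2n-k}=\pm\chi^{nb_{k}}$.

If the determinant class is absolute, then its conjugate, taken in ad\`elic
cohomology with Tate twist $kb_{k}/2$, is rational. This says that
$d_{k}\chi^{-kb_{k}/2}$ is rational, and so it equals $\pm1$.
\end{proof}

\subsection{The genus of a finite spectrum}

The next proposition belongs to the theory of the genus due to Freyd \cite{fr}
and Zabrodsky \cite{za}; see also \cite{dk}. We prove it in order to have a
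modulus that depends only on the dimension.

\begin{proposition}\label{genus}
Let $X$ and $Y$ be finite spectra with cells in dimensions $1,\dots,2n$. If
there is a profinite equivalence $f\colon X\to Y$ with
$d_{k}(f)\equiv\pm1\pmod{e_{n}}$ for each $k$, then $X\simeq Y$.
\end{proposition}

\begin{proof}
Put $e=e_{n}$. By the Atiyah--Hirzebruch spectral sequence, $\sqrt{e}$ times
any class in $H^{k}(X,\Z)$ is represented by a stable map $X\to S^{k}$, and
$\sqrt{e}$ times any class in $H_{k}(Y,\Z)$ by a stable map $S^{k}\to Y$.
Taking sums of composites, we see that every graded homomorphism
$L^{*}(Y)\to L^{*}(X)$ divisible by $e$ is induced by a stable map. The same is
true with $X$ in place of $Y$.

Therefore a graded automorphism of $L^{*}(X)\otimes\Z_{p}$ congruent to $1$
modulo $e$ lies, together with its inverse, in the image of
$\{X,X\}\otimes\Z_{p}$. This last ring is semilocal, and so units in its
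quotients lift to units. After composing $f$ with a profinite self-equivalence
of $X$, we may thus assume that $d_{k}(f)=\pm1$ for each $k$.

Let $m$ be the order of the torsion subgroup of $H^{*}(X,\Z)$, which is also
that for $Y$. As $\SL_{b}(\Z)\to\SL_{b}(\Z/em)$ is surjective, there is a
graded isomorphism $u\colon L^{*}(Y)\to L^{*}(X)$ congruent to $f^{*}$ modulo
$em$. Choose $g_{0}\in\{X,Y\}$ congruent to $f$ modulo $em$. Then
$(u-g_{0}^{*})/m$ is divisible by $e$, and so it is induced by some
$g_{1}\in\{X,Y\}$. The map $g=g_{0}+mg_{1}$ induces $u$ on $L^{*}$, hence an
isomorphism on mod $p$ cohomology for $p\nmid m$. For $p\mid m$ it agrees with
$f$ on mod $p$ cohomology. Thus $g$ is an equivalence.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Extend $f_{\sigma}$ over $S^{k}$ by multiplication by
$d_{k}(f_{\sigma})^{-1}$. All determinants become $\pm1$, and Proposition
\ref{genus} gives the first assertion of (a). If
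$d_{k}(f_{\sigma})\equiv\pm d_{k}(f_{\tau})\pmod{e_{n}}$ for $k=1,\dots,2n$,
then the same proposition, applied to $f_{\tau}f_{\sigma}^{-1}$, shows that
$\sigma V\simeq\tau V$. This gives the second assertion.

Under either hypothesis in (b), Lemma \ref{det} shows that the wedge of $r$
copies of $f_{\sigma}$ has determinants
\[
d_{k}(f_{\sigma})^{r}=\pm\bigl(\chi(\sigma)^{r}\bigr)^{kb_{k}/2}
\equiv\pm1\pmod{e_{n}},
\]
and Proposition \ref{genus} applies again. \qed

\section{The examples}

We shall prove the following two statements.

\begin{theorem}\label{t2}
For every $N\geq2$, there is a variety $V$, defined over a cyclotomic field,
such that for all $\sigma,\tau\in\Aut(\C)$ and all $r\geq1$,
\[
r(\sigma V)\simeq r(\tau V)\quad\Longrightarrow\quad
\chi(\sigma)^{r}\equiv\pm\chi(\tau)^{r}\pmod N.
\]
\end{theorem}

\begin{theorem}\label{t3}
For every $N\geq2$, there is a simply connected variety $W$, defined over a
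number field, such that for all $\sigma,\tau\in\Aut(\C)$,
\[
\sigma W\simeq\tau W\quad\Longrightarrow\quad
\chi(\sigma)^{2}\equiv\pm\chi(\tau)^{2}\pmod N.
\]
\end{theorem}

Statements (a) and (b) of the introduction follow on taking $\tau=1$ and $N$
sufficiently divisible; for (b), note that $-1$ is not a square in $\Zh$.

As in \cite{ab}, our first varieties are quotients of complete intersections by
finite groups with few automorphisms. Stable maps, however, include transfers,
and so we have to control homomorphisms defined on subgroups as well. The first
three subsections do this, and the next two construct the varieties.

\subsection{The Segal conjecture}

Let $P$ be a finite group and $G$ a compact Lie group. Let $A(P,G)$ be the free
abelian group on the conjugacy classes of pairs $(H,\varphi)$, with $H$ a
subgroup of $P$ and $\varphi\colon H\to G$ a homomorphism. It is a finitely
generated module over the Burnside ring of $P$. A pair $(H,\varphi)$ defines a
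stable map $BP_{+}\to BH_{+}\to BG_{+}$, namely the transfer followed by
$B\varphi$.

\begin{theorem}[Carlsson \cite{ca}; May, Snaith and Zelewski \cite{msz}]
This construction identifies $\{BP_{+},BG_{+}\}$ with the completion of
$A(P,G)$ at the augmentation ideal $J$ of the Burnside ring of $P$.
\end{theorem}

\begin{corollary}\label{segal}
Every stable map $BP\to BG$ acts on integral cohomology of positive degree as
an integral linear combination of the operators
$\tr_{H}^{P}\circ\,\varphi^{*}$.
\end{corollary}

\begin{proof}
By the theorem, $\{BP_{+},BG_{+}\}$ is the sum of the image of $A(P,G)$ and
$J\cdot\{BP_{+},BG_{+}\}$. A finite $P$-set acts through a stable self-map of
$BP_{+}$ that multiplies cohomology by the cardinality of the set. Hence the
maps in the second summand are zero on cohomology.
\end{proof}

\subsection{A rigid central extension}

Fix a prime $p$. Let $\mathfrak{a}$ be a $\Q_{p}$-vector space with basis
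$t_{1},t_{2}$, let $\alpha_{1},\alpha_{2}$ be the dual basis, and put
$\alpha_{3}=2\alpha_{1}+3\alpha_{2}$. Let $\mathfrak{w}$ have basis
$x_{i},y_{i}$ ($i=1,2,3$), with the symplectic form $\omega$ for which the
$(x_{i},y_{i})$ are mutually orthogonal hyperbolic pairs. Let $\mathfrak{a}$
act on $\mathfrak{w}$ by
\[
t\cdot x_{i}=\alpha_{i}(t)x_{i},\qquad t\cdot y_{i}=-\alpha_{i}(t)y_{i}.
\]
The form $\omega$ is invariant, and so we get a Lie algebra
$\mathfrak{g}=\mathfrak{a}\oplus\mathfrak{w}\oplus\Q_{p}z$ by making $z$
central and setting
\[
[t_{1},t_{2}]=z,\qquad[t,w]=t\cdot w,\qquad[w,w']=\omega(w,w')z
\qquad(t\in\mathfrak{a},\ w,w'\in\mathfrak{w}).
\]

\begin{lemma}\label{lie}
If an endomorphism $\varphi$ of $\mathfrak{g}$ satisfies $\varphi(z)=az$, then
$a=0$ or $a=1$.
\end{lemma}

\begin{proof}
Assume that $a\neq0$. As $\varphi$ preserves
$[\mathfrak{g},\mathfrak{g}]=\mathfrak{w}\oplus\Q_{p}z$, it induces linear maps
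$\psi$ on $\mathfrak{a}$ and $g$ on $\mathfrak{w}$. They satisfy
\[
\omega(gw,gw')=a\,\omega(w,w'),\qquad g(t\cdot w)=\psi(t)\cdot gw.
\]
The first equation shows that $g$ is invertible. The second then shows that
composition with $\psi$ permutes the six weights $\pm\alpha_{i}$. Up to sign,
the only primitive integral relation among the $\alpha_{i}$ is
$2\alpha_{1}+3\alpha_{2}-\alpha_{3}=0$, and its coefficients have distinct
absolute values. Hence $\psi$ is a scalar $\varepsilon=\pm1$.

Write $\varphi(t_{i})\equiv\varepsilon t_{i}+w_{i}$ modulo $z$, with
$w_{i}\in\mathfrak{w}$. The equation $[\varphi(t_{1}),\varphi(t_{2})]=az$ says
that
\[
t_{1}\cdot w_{2}=t_{2}\cdot w_{1},\qquad a=1+\omega(w_{1},w_{2}).
\]
Since no weight is zero, the first equation can be solved in each weight space
to give a $w$ with $w_{1}=t_{1}\cdot w$ and $w_{2}=t_{2}\cdot w$. The
components of $w_{1}$ and $w_{2}$ in each plane $\langle x_{i},y_{i}\rangle$
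are then multiples of one vector. Thus $\omega(w_{1},w_{2})=0$, and $a=1$.
\end{proof}

\begin{para}\label{gamma}
Let $\Lambda$ be $p^{2}$ times the $\Z_{p}$-span of our basis of
$\mathfrak{g}$. Then $[\Lambda,\Lambda]\subset p^{2}\Lambda$, and so the
Campbell--Hausdorff formula makes $\Lambda$ into a uniform pro-$p$ group
$\Gamma$ with Lie algebra $\mathfrak{g}$ \cite[Chapter 9]{ddms}. The set
$\Gamma_{i}=p^{i}\Lambda$ of $p^{i}$th powers is an open normal subgroup. The
element $\gamma=p^{2}z$ is central, and it has order $p^{i}$ in
$\Gamma/\Gamma_{i}$.
\end{para}

\begin{lemma}\label{finite}
For every $m\geq1$, there is an $\ell\geq m$ with the following property: if
$\varphi\colon\Gamma_{m}\to\Gamma/\Gamma_{\ell}$ is a continuous homomorphism
and $a\in\Z_{p}$ is such that
$\varphi(\gamma^{p^{m}})=\gamma^{ap^{m}}\Gamma_{\ell}$, then
$a^{2}\equiv a\pmod{p^{m}}$.
\end{lemma}

\begin{proof}
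For given $\ell$, the pairs $(\varphi,a)$ contradicting the statement form a
compact set, because $\Gamma_{m}$ is topologically finitely generated. These
sets form an inverse system. If none were empty, an element of the limit would
be a continuous homomorphism $\varphi\colon\Gamma_{m}\to\Gamma$ with
$\varphi(\gamma^{p^{m}})=\gamma^{ap^{m}}$ and $a^{2}\neq a$. Such a
homomorphism is analytic, and its differential would contradict Lemma
\ref{lie}.
\end{proof}

\begin{para}\label{G}
Let $N\geq2$. For each prime power $p^{m}>1$ exactly dividing $N$, choose
$\ell$ as in Lemma \ref{finite}, and put $\Pi_{p}=\Gamma/\Gamma_{\ell}$.
Identify the central subgroup generated by $\gamma$ with $\mu_{p^{\ell}}$. Then
$\Pi=\prod_{p\mid N}\Pi_{p}$ has a central subgroup $\mu_{M}$, where $M$ is the
product of the $p^{\ell}$. We define
\[
G=G_{N}=(\Pi\times T)/\{(\xi,\xi^{-1})\mid\xi\in\mu_{M}\}.
\]
This is a compact Lie group containing $\Pi$ and $T$. Because $\Pi_{p}$ has
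exponent $p^{\ell}$ and contains $\mu_{p^{\ell}}$,
\begin{equation}\label{tors}
\Pi_{p}=\{g\in G\mid g^{p^{\ell}}=1\}.
\end{equation}
The subgroup $T$ is central, of finite index $c$ say. The transfer
$\lambda\colon G\to T$ is therefore the character $g\mapsto g^{c}$. With
$y=c_{1}(\lambda)\in H^{2}(BG,\Z)$, we have $H^{*}(BG,\Q)=\Q[y]$.
\end{para}

\subsection{Stable rigidity}

\begin{proposition}\label{rigid}
There is an $n_{0}\geq8$ with the following property. Let $D$ be a finite
complex admitting an $n_{0}$-connected map $\kappa\colon D\to BG_{N}$. Then
$L^{2}(D)$ and $L^{4}(D)$ have rank one, and the scalars by which any profinite
map $D\to D$ acts on $L^{2}(D)\otimes\Zh$ and $L^{4}(D)\otimes\Zh$ are
congruent modulo $N$.
\end{proposition}

\begin{proof}
The ranks are clear, and the congruence can be proved one prime at a time. Fix
$p$, $m$ and $\ell$ as in (\ref{G}), and let $p^{\nu}$ be the exact power of
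$p$ dividing $c$. Put
\[
s=2\nu+m+\ell,\qquad\mu=\mu_{p^{s}},\qquad P=\Pi_{p}\cdot\mu\subset G.
\]
Thus $P$ is a finite $p$-group, and $\mu$ is central in it. Let
$v\in H^{2}(B\mu,\Z)$ be the Chern class of the inclusion $\mu\to T$. For a
stable map $F\colon BP\to BG$, define $I_{1}(F),I_{2}(F)\in\Z/p^{s}$ by
\[
F^{*}(y^{k})|_{B\mu}=I_{k}(F)\,v^{k}.
\]

\emph{Step 1.} We claim that
\begin{equation}\label{key}
I_{2}(F)\equiv c\,I_{1}(F)\pmod{p^{2\nu+m}}.
\end{equation}
By Corollary \ref{segal}, we may suppose that
$F^{*}=\tr_{H}^{P}\circ\,\varphi^{*}$. The homomorphism $\varphi$ maps the
cyclic group $(\mu\cap H)^{c}$ into $T$, and so it is given there by
$\xi\mapsto\xi^{a}$ for some integer $a$. For $\xi\in\mu\cap H$, we then have
$\lambda(\varphi(\xi))=\varphi(\xi^{c})=\xi^{ca}$. Since $\mu$ is central, the
double coset formula gives
\[
I_{k}(F)=[P:\mu H]\,[\mu:\mu\cap H]\,(ca)^{k}=[P:H]\,(ca)^{k}.
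\]
So it suffices to show that $p^{m}$ divides $[P:H](a^{2}-a)$.

We may assume that $[P:H]<p^{m}$. Then $H$ contains the $p^{m}$th power of each
$g\in P$, as one sees from the orbit of the trivial coset under
$\langle g\rangle$. In particular, $H$ contains $\Gamma_{m}/\Gamma_{\ell}$, and
$(\mu\cap H)^{c}$ contains $\mu_{p^{\ell}}$. By (\ref{tors}), $\varphi$ maps
$\Gamma_{m}/\Gamma_{\ell}$ into $\Gamma/\Gamma_{\ell}$, and it raises the image
of $\gamma^{p^{m}}$ to the power $a$. Lemma \ref{finite} now shows that
$p^{m}$ divides $a^{2}-a$, which proves (\ref{key}).

\emph{Step 2.} We pass to a finite skeleton. Let $K_{i}$ be the $i$-skeleton of
a model of $BP$ of finite type, and let $M_{i}=\{K_{i},BG\}$. The definition of
$I_{1}$ and $I_{2}$ makes sense on $M_{i}\otimes\Z_{p}$ for $i\geq5$, and it
depends only on the restriction to $K_{5}$.

After $p$ has been inverted, the spectrum $K_{i+1}$ is $i$-connected. The
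inclusion $K_{i}\to K_{i+1}$ therefore has $p$-power order as a stable map.
Hence the image of $M_{i+1}\to M_{i}$ is a finite $p$-group, and it coincides
with the image of $M_{i+1}\otimes\Z_{p}\to M_{i}\otimes\Z_{p}$. It follows
that, for some $n>5$, the image of $M_{n}\otimes\Z_{p}$ in
$M_{5}\otimes\Z_{p}$ equals that of $\varprojlim M_{i}$. As
$\{BP,BG\}\to\varprojlim M_{i}$ is surjective, (\ref{key}) holds for every
$F\in M_{n}\otimes\Z_{p}$. We take $n_{0}\geq8$ to be at least this $n$ for
every $p\mid N$.

\emph{Step 3.} The natural map $K_{n}\to BG$ lifts, up to homotopy, to a map
$\iota\colon K_{n}\to D$. Let $f\in\{D,D\}\otimes\Z_{p}$ act on
$L^{2k}(D)\otimes\Z_{p}$ by $u_{k}$ ($k=1,2$). Then
$f^{*}\kappa^{*}y^{k}=\kappa^{*}(u_{k}y^{k}+\theta_{k})$ for a torsion class
$\theta_{k}$ on $BG$. This class vanishes on $BT$, and hence on $B\mu$.
Therefore $I_{k}(\kappa f\iota)=u_{k}c^{k}$, and (\ref{key}) becomes
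\[
c^{2}u_{2}\equiv c^{2}u_{1}\pmod{p^{2\nu+m}}.
\]
Thus $u_{1}\equiv u_{2}\pmod{p^{m}}$.
\end{proof}

\begin{corollary}\label{matrix}
For such a $D$ and any $r\geq1$, the determinants of a profinite map
$rD\to rD$ on $L^{2}\otimes\Zh$ and on $L^{4}\otimes\Zh$ are congruent modulo
$N$.
\end{corollary}

\begin{proof}
The map is a matrix of profinite maps $D\to D$, and so the two induced matrices
are congruent entry by entry.
\end{proof}

\subsection{Quotients of complete intersections}\label{gs}

We prove Theorem \ref{t2} by applying the Godeaux--Serre construction
\cite[\S20]{se58} to a projective representation of $\pi=G/T$.

Let $U$ be the representation of $G$ induced from the identity character of
$T$. The group $T$ acts on $U$ by scalars. An element outside $T$ permutes the
coordinate lines nontrivially, and so it does not act by a scalar. Take
$n\geq n_{0}$ and $d>n$. Each nontrivial element of $\pi$ has fixed locus of
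codimension at least $d$ in $\PP(U^{d})$. Embed $\PP(U^{d})/\pi$ in a
projective space by invariant forms of a suitable degree, and let $V$ be a
general linear section of dimension $n$. It avoids the images of the fixed
loci, and it is smooth by Bertini's theorem. Thus $V=Y/\pi$, where
$Y\subset\PP(U^{d})$ is a smooth complete intersection on which $\pi$ acts
freely. As a representation of $\Pi$, the space $U$ is defined over
$\Q(\mu_{M})$, and so $V$ can be chosen over this field.

The unit vectors lying over $Y$ form a principal $G$-bundle over $V$. By the
Lefschetz theorem its total space is $(n-1)$-connected, and so its classifying
map $\kappa\colon V\to BG$ is $n$-connected. The class $\kappa^{*}y$ is the
Chern class of an algebraic line bundle, whose pull-back to $Y$ is
$\mathcal{O}(-c)$. This class and its square span $H^{2}(V,\Q)$ and
$H^{4}(V,\Q)$. From (\ref{c1}) and the equality
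$\Zh^{\times}\cap\Q^{\times}=\{\pm1\}$, we get
\[
d_{2}(f_{\sigma})=\pm\chi(\sigma),\qquad
d_{4}(f_{\sigma})=\pm\chi(\sigma)^{2}.
\]

Suppose that $g\colon r(\sigma V)\to r(\tau V)$ is a stable equivalence, and
put $x=\chi(\sigma)/\chi(\tau)$. The profinite map
\[
rV\xrightarrow{\ \vee f_{\sigma}\ }r(\sigma V)\xrightarrow{\ g\ }
r(\tau V)\xrightarrow{\ \vee f_{\tau}^{-1}\ }rV
\]
has determinant $\pm x^{r}$ in degree $2$ and $\pm x^{2r}$ in degree $4$. By
Corollary \ref{matrix}, $x^{r}\equiv\pm1\pmod N$. This proves Theorem
\ref{t2}. \qed

\begin{remark}
All the conjugates of $V$ have the same finite nilpotent fundamental group
$\pi$. Their universal covers are diffeomorphic, being complete intersections
of the same multidegree. By Theorem \ref{t1}(a), they also give examples in
which spheres cannot be cancelled from a wedge.
\end{remark}

\subsection{Simply connected examples}

Blow-ups are used in \cite{sc} to transfer a difference between conjugates to a
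simply connected variety. We do the same, but we need the rigid classes to
split off stably, up to a bounded factor, and to be the only rational classes
in their degrees. We arrange this by using a centre of codimension two whose
normal bundle is highly divisible.

In this subsection $G=G_{4N}$, and $n\geq n_{0}$ is fixed, with $n_{0}$ given
by Proposition \ref{rigid} for $4N$. The first lemma adapts the approximation
of classifying spaces by linear sections of quotients, for which see
\cite{ek}.

\begin{lemma}\label{ambient}
For every $j\geq1$, there are a simply connected variety $A$ of dimension
$n+1$, a smooth divisor $D\subset A$, and an $n$-connected map $D\to BG$, such
that
\begin{enumerate}
\item[(i)] $H^{i}(A,\Q)=0$ for odd $i\leq7$;
\item[(ii)] the normal bundle of $D$ is the pull-back of the line bundle on
$BG$ defined by $\lambda^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
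The auxiliary varieties in this proof may be singular or open. Let $K$ be the
kernel of $\lambda^{j}$, and put $k=cj$. Then $K$ is finite,
$K\cap T=\mu_{k}$, and the complexification of $G$ is
$G_{\C}=K\cdot\C^{\times}$. With $U$ as in \S\ref{gs}, embed $K$ in
$\mathcal{G}=\SL_{c+1}(\C)$ by means of $U\oplus(\det U)^{-1}$. The affine
variety $\mathcal{G}/K$ is a closed orbit $\mathcal{G}v_{1}$ in some
representation $R_{1}$. Let $R=\End(\C^{c+1})\oplus R_{1}$, with $\mathcal{G}$
acting on the first summand by left multiplication. For a large integer $d$,
consider the projective variety
\[
X=\PP(R^{d}\oplus\C^{d})/\!\!/\mathcal{G},
\]
where the action on $\C^{d}$ is trivial.

Let $\Omega$ be the open set of $(v,w)\in R^{d}\oplus\C^{d}$ such that $w\neq0$
and $v$ has closed orbit and trivial stabilizer. The condition on $v$ holds as
soon as one of its $d$ matrix components is invertible. Hence the complement of
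$\Omega$ has codimension at least $d$, and $\Omega$ is $(2d-2)$-connected. The
free quotient $X^{\circ}=\Omega/(\mathcal{G}\times\C^{\times})$ is a smooth
open subset of $X$, whose complement has codimension at least
$d-\dim\mathcal{G}$. It approximates $B\mathcal{G}\times B\C^{\times}$. So, for
large $d$, it is simply connected and has no odd rational cohomology in degrees
at most $7$.

Let $o\in X$ be the image of $(v,w)$, where $w\neq0$, and $v$ has component
$(0,v_{1})$ in the first copy of $R$ and $0$ in the others. By Luna's slice
theorem \cite{lu}, the analytic germ $(X,o)$ is isomorphic to
$(\mathcal{N}/K,0)$, where $\mathcal{N}$ is a representation of $K$ containing
$R^{d-1}$, and hence $U^{d-1}$. The free $K$-orbits correspond to points of
$X^{\circ}$.

For $1\leq i\leq k$, let $\xi\in\C^{\times}$ act as $\xi^{i}$ on the subspace
of $\mathcal{N}$ on which $\mu_{k}$ acts by the $i$th power. This extends the
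action of $K$ to $G_{\C}$, and on $U^{d-1}$ it gives the original action. The
weights being positive, only finitely many elements of $G_{\C}$ fix a nonzero
vector. As $U$ is faithful, the complement of the set $\mathcal{N}^{\circ}$ of
vectors with trivial stabilizer has codimension at least $d-1$. Thus
$D^{\circ}=\mathcal{N}^{\circ}/G_{\C}$ has a $(2d-3)$-connected map to $BG$.

Let $G_{\C}$ act on $\C$ through $\lambda^{-j}$. Then
\[
\bigl((\mathcal{N}\smallsetminus0)\times\C\bigr)/G_{\C}\longrightarrow
\mathcal{N}/K
\]
is the weighted blow-up of the origin: it is the blow-up of the ideal generated
by the $K$-invariant polynomials of weight at least $kl$, for $l$ sufficiently
divisible. This ideal has finite colength, and so the corresponding blow-up
$\widetilde{X}\to X$ at $o$ is a projective variety. Its exceptional divisor
contains $D^{\circ}$ as an open subset. Near $D^{\circ}$, the variety
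$\widetilde{X}$ is the total space of the line bundle defined by
$\lambda^{-j}$, and the points off the zero section lie in $X^{\circ}$.

Hence $A^{\circ}=X^{\circ}\cup D^{\circ}$ is a smooth open subset of
$\widetilde{X}$, whose complement has codimension at least
$d-\dim\mathcal{G}$. It is simply connected because $X^{\circ}$ is. The Gysin
sequence
\[
H^{i-2}(D^{\circ},\Q)\to H^{i}(A^{\circ},\Q)\to H^{i}(X^{\circ},\Q)
\]
shows that it satisfies (i). For large $d$, a general linear section $A$ of
$\widetilde{X}$ of dimension $n+1$ lies in $A^{\circ}$, is smooth, and meets
$D^{\circ}$ transversally in a divisor $D$. By the Lefschetz theorem for smooth
quasi-projective varieties \cite[II.1.2]{gm}, $A\to A^{\circ}$ is
$(n+1)$-connected and $D\to D^{\circ}$ is $n$-connected. The lemma follows.
\end{proof}

For a finite pointed $T$-complex $\Phi$, form the bundle over $\PP^{n}$ with
fibre $\Phi$ associated with $\mathcal{O}(j)$. Let $\Phi(j)$ be the space
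obtained from it by collapsing the section of base points.

\begin{lemma}\label{extend}
If $\Phi$ has no odd rational cohomology, then any stable map $\Phi\to S^{2}$
extends to $\Phi(j)$ for all sufficiently divisible $j$.
\end{lemma}

\begin{proof}
The subspaces $\PP^{i}$ define a filtration of $\Phi(j)$ with quotients
$S^{2i}\wedge\Phi$. Given an extension over $\PP^{i-1}$, the obstruction to
extending it over $\PP^{i}$ lies in $\{S^{2i-1}\wedge\Phi,S^{2}\}$, which is a
finite group. Raising the homogeneous coordinates to the power $l$ gives a map
$\Phi(jl)\to\Phi(j)$. On the $i$th quotient it is stably multiplication by
$l^{i}$. For a suitable $l$, the pulled-back extension therefore has zero
obstruction. Now use induction on $i$; the same maps carry an extension for $j$
to one for every multiple of $j$.
\end{proof}

\begin{para}\label{W}
We apply Lemma \ref{extend} to two maps. The first is the identity of
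$S^{2}=\C\cup\{\infty\}$. For the second, let $T$ act on $\C\oplus\C$ through
the first summand, and let $\Phi$ be the Thom space of $\mathcal{O}(-1)$ over
$\PP(\C\oplus\C)$. Then $\Phi$ is the cone on the Hopf map, which has stable
order $2$. So there is a stable map $\Phi\to S^{2}$ of degree $2$ on the bottom
cell.

Choose a $j$ for which both maps extend, and let $D\subset A$ be given by Lemma
\ref{ambient} for this $j$. Let $S$ be a rational elliptic surface, and let $C$
be a smooth fibre. We define
\[
W=\text{the blow-up of }A\times S\text{ along }Z=D\times C.
\]
It is simply connected. Since $A\times S$ and $D$ have no odd rational
cohomology in degrees at most $7$,
\[
H^{5}(W,\Q)\cong H^{2}(D,\Q)\otimes H^{1}(C,\Q),\qquad
H^{7}(W,\Q)\cong H^{4}(D,\Q)\otimes H^{1}(C,\Q).
\]
In particular, $b_{5}(W)=b_{7}(W)=2$.
\end{para}

\begin{proposition}\label{rigidW}
The determinants of a profinite map $F\colon W\to W$ on $L^{5}(W)\otimes\Zh$
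and on $L^{7}(W)\otimes\Zh$ are congruent modulo $N$.
\end{proposition}

\begin{proof}
The normal bundle of $Z$ is $\mathcal{L}\oplus\mathcal{O}$, where $\mathcal{L}$
comes from the normal bundle of $D$. As $D$ has real dimension $2n$, the bundle
$\mathcal{L}$ is topologically a pull-back of $\mathcal{O}(j)$ from $\PP^{n}$.
Let $\iota\colon E\to W$ be the exceptional divisor, let $\rho\colon E\to Z$ be
the projection, and let $\Theta$ be the Thom space of the normal bundle
$\mathcal{O}_{E}(-1)$.

The second map in (\ref{W}) yields a stable map $\Theta\to S^{2}$ representing
twice the Thom class. Together with the Pontryagin--Thom collapse and the Thom
diagonal, it gives a stable map
\[
q\colon W\to\Theta\to\Theta\wedge Z_{+}\to S^{2}\wedge Z_{+},
\qquad q^{*}=\pm2\,\iota_{*}\rho^{*}.
\]
In the same way, the first map in (\ref{W}) yields a stable equivalence from
the Thom space of $\mathcal{L}$ to $S^{2}\wedge Z_{+}$, inducing the Thom
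isomorphism. This Thom space is the quotient of $E$ by a section of $\rho$, and
so it is stably the summand of $E_{+}$ killed by $\rho$. We obtain a stable map
\[
i\colon S^{2}\wedge Z_{+}\to E_{+}\to W,\qquad i^{*}=\pm\rho_{*}\iota^{*}.
\]
Now $\iota^{*}\iota_{*}$ is multiplication by $c_{1}(\mathcal{O}_{E}(-1))$,
which has degree $-1$ on the fibres of $\rho$. Hence $i^{*}q^{*}=\pm2$.

Stably, $S^{1}\vee S^{1}$ is a wedge summand of the torus $C$. Therefore
$S^{3}\wedge(D\vee D)$ is a wedge summand of $S^{2}\wedge Z_{+}$, and we
replace $i$ and $q$ with their composites with its inclusion and projection. In
degrees $5$ and $7$, the lattices $L^{k}$ of this summand and of $W$ all have
rank two. In each of these degrees, the determinant of $qFi$ is thus $4$ times
that of $F$. By Corollary \ref{matrix}, the two determinants of $qFi$ are
congruent modulo $4N$.
\end{proof}

To finish the proof of Theorem \ref{t3}, spread $W$ out to a smooth projective
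family over a connected base defined over $\overline{\Q}$, and replace it with
a fibre over an algebraic point. This does not change its diffeomorphism type,
and so Proposition \ref{rigidW} remains true. Let
$g\colon\sigma W\to\tau W$ be a stable equivalence, and put
$x=\chi(\sigma)/\chi(\tau)$. By the odd case of Lemma \ref{det}, the
determinants of $f_{\tau}^{-1}gf_{\sigma}$ in degrees $5$ and $7$ are
$\pm x^{5}$ and $\pm x^{7}$. Hence $x^{2}\equiv\pm1\pmod N$. \qed

\subsection{Embeddings of the field of definition}

The variety $V$ of \S\ref{gs} has a model over $\Q(\mu_{M})$, and $N$ divides
$M$. Index the complex embeddings of this field by $(\Z/M)^{\times}$. Theorem
\ref{t2} says that the embeddings $a$ and $b$ give stably inequivalent complex
varieties unless $a\equiv\pm b\pmod N$. The model therefore gives rise to at
least $\frac12|(\Z/N)^{\times}|$ stable homotopy types. So the number of stable
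types among the conjugates of a variety can be arbitrarily large, although, by
Theorem \ref{t1}(a), it is bounded in each dimension.

\begin{remark}
Three points are left open. The integers $\ell$ and $n_{0}$ come from
compactness arguments, and we do not know the least dimension in which
conjugation can change the stable type. We have no simply connected example for
an automorphism with $\chi(\sigma)^{2}=1$ and $\chi(\sigma)\neq\pm1$. Finally,
when $\chi(\sigma)=\pm1$, we have proved unconditionally that
$V\vee V\simeq\sigma V\vee\sigma V$, but not that $V\simeq\sigma V$. By Theorem
\ref{t1}(b), a variety for which the latter fails would have a determinant
class that is not absolute, and hence would disprove the Hodge conjecture.
\end{remark}

\end{document}
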